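\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Drop}{\operatorname{Drop}}

\begin{document}

\title[Moderate deviations and droplet condensation]{Process level moderate deviations and droplet condensation for the Ising model in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Empirical fields of weakly dependent spatial systems obey moderate deviation principles with a quadratic rate function. We determine what replaces this when two phases coexist. For the Ising model on $\Z^d$, $d\ge3$, at every temperature below the critical one, we prove a process level principle on all scales between the central limit theorem and the law of large numbers. In volume $n$ the rate function is quadratic below the scale $n^{d/(d+1)}$, at which a surface term enters. We deduce the droplet condensation transition predicted by Biskup, Chayes and Koteck\'y, with its exact threshold, which they had proved in the plane. We also show that the droplet converges to the Wulff crystal in Hausdorff distance.
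\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Terminology}
Consider the nearest neighbor Ising model on $\Z^d$, $d\ge3$, in zero field, at a fixed inverse temperature $\beta>\beta_c$. Let $\mu^+,\mu^-$ be its plus and minus states and let $m^*=\mu^+(\sigma_0)>0$. Put
$$\Lambda=\{0,\dots,L\}^d,\qquad n=|\Lambda|,\qquad M=\sum_{x\in\Lambda}\sigma_x,\qquad \kappa=\frac{d-1}{d}.$$
All limits are taken as $L\to\infty$, and distances refer to the maximum norm. For $B\subseteq\Z^d$ we write $\partial B$ for the set of sites of $B$ having a neighbor outside $B$, $E(B)$ for the set of edges with both ends in $B$, and $B^k$ for the $k$-neighborhood of $B$. Under $\mu^+_\Lambda$ the spins on $\partial\Lambda$ and outside $\Lambda$ are fixed to be $+1$. Positive constants $c,c'$ may change from line to line.

We study deviations of size $v=v_L$ in two settings.

{\bf (A)} The spins have law $\mu^+$, the domain is $\cD=\Z^d$, and $n^{1/2}\ll v\ll n$.

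{\bf (B)} The spins have law $\mu^+_\Lambda$, the domain is $\cD=\Lambda$, and $n^{\kappa+\eps_0}\le v\ll n$ for some $\eps_0>0$.

The lower bound in {\bf (B)} makes $v$ larger than the boundary correction to $\EE M$. Both ranges contain the scale $n^{d/(d+1)}$.

We denote by $\PP$ the Edwards--Sokal coupling, see \cite{G}. Given $\sigma$, each edge of $E(\cD)$ joining equal spins is opened independently with probability $p=1-e^{-2\beta}$, and the other edges of $E(\cD)$ are closed. Edges outside $E(\cD)$ are open. The edge configuration $\omega$ follows the FK (random cluster) measure with $q=2$. It has one infinite cluster, whose sign is $+$, and given $\omega$ the finite clusters have independent fair signs. We realize these signs by attaching independent signs, called marks, to all sites, and letting a finite cluster use the mark of its lexicographically first site. The marks in $B$ and the edges in $E(B)$ generate a $\sigma$-field $\cF_B$.

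We use three known results, all valid for every $\beta>\beta_c$. The first is the mixing estimate of Duminil-Copin, Goswami and Raoufi \cite{DGR}.

{\bf (M)} The wired and free FK measures on $[-k,k]^d$ give an edge at the origin probabilities of being open which differ by at most $c'e^{-ck}$.

A box has \emph{size} $N$ if its sides lie between $N$ and $2N$. It is \emph{good} if its own open edges form exactly one cluster of diameter at least $N^{1/(d+3)}$, and this \emph{crossing cluster} touches all faces. The second result is Pisztora's estimate \cite[Theorem 3.1]{P}, extended up to $\beta_c$ by Bodineau \cite{B2}.

{\bf (P)} For large $N$, under the FK measure on a box of size $N$ with any boundary condition, the box is good with probability at least $1-\exp(-cN^{1/(d+3)})$.

For $S\subseteq\R^d$ let $\mathcal P(S)$ be the integral of the surface tension over the reduced boundary of $S$. Let $W_u$ be the Wulff crystal of volume $u$, a convex body, and put $w=\mathcal P(W_1)>0$. Then $\mathcal P(S)\ge w|S|^\kappa$. Moreover, sets with $|S|\to u$ and $\mathcal P(S)\to wu^\kappa$ converge to $W_u$ in $L^1$ up to translations \cite{FMP}. The third result is the Wulff theorem of Bodineau \cite{B1} and Cerf and Pisztora \cite{CP}, in the form given in \cite{CP}. Its hypotheses were verified in \cite{B2,B3}.

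{\bf (W)} Under $\mu^+_\Lambda$ the profile $y\mapsto\sigma_{\lfloor Ly\rfloor}$ satisfies a large deviation principle (LDP) with speed $L^{d-1}$ in the unit ball of $L^\infty([0,1]^d)$ with the weak$^*$ topology. The good rate function equals $\mathcal P(S)$ at $m^*(1-2\cdot{\bf 1}_S)$, $S\subseteq[0,1]^d$, and is infinite elsewhere.

\subsection{Process level moderate deviation principles}
Let $\cM$ be the space of linear forms on local functions of the spins, that is, of signed local measures, with the topology of pointwise convergence. It is a copy of $\R^{\mathbb N}$, and we fix a product metric on it. With $\tau_x$ denoting the shift, the rescaled empirical field is
$$\Theta_L(f)=\frac1v\sum_{x\in\Lambda}\bigl(f(\tau_x\sigma)-\mu^+(f)\bigr).$$
The series $V(f)=\sum_x\operatorname{Cov}_{\mu^+}(f,f\circ\tau_x)$ converges absolutely by \cite{DGR} and the FKG inequality. The susceptibility is $\chi=V(\sigma_0)>0$. Put
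$$I_0(\Theta)=\sup_f\Bigl(\Theta(f)-\frac12V(f)\Bigr),\qquad a=\min\Bigl(\frac{v^2}n,\,v^\kappa\Bigr).$$

\begin{theorem}\label{T1}
In setting {\bf (A)} or {\bf (B)} suppose that $v^{(d+1)/d}/n\to\gamma\in[0,\infty]$. Put $J=(1\vee\gamma)I_0$ and $w_\gamma=(1\vee\gamma^{-1})w$, with the convention $\infty\cdot0=0$. Then $\Theta_L$ satisfies the LDP on $\cM$ with speed $a$ and good rate function
$$I(\Theta)=\inf_{s\ge0}\bigl\{J\bigl(\Theta-s(\mu^--\mu^+)\bigr)+w_\gamma s^\kappa\bigr\}.$$
\end{theorem}

For $\gamma=0$ the rate function is $I_0$. For $\gamma=\infty$ it is finite only on the ray spanned by $\mu^--\mu^+$. In between, a deviation is shared between the bulk and a droplet of the minus phase of volume $sv$.

Our starting point is the process level principle of Eichelsbacher and Schreiber \cite{ES} for stabilizing functionals of Poisson input; see \cite{ERS} for later developments. There the rate function is quadratic, and it is obtained from a limit of log-Laplace functionals. Here that limit can be infinite even when $\gamma=0$. Indeed, flipping all spins inside $\Lambda$ costs a factor $e^{-O(n^\kappa)}$, so $a^{-1}\log\EE e^{-a\Theta_L(\sigma_0)}\to\infty$ when $n^\kappa\ll v\ll n^{d/(d+1)}$. In \cite{ES} the quadratic rate function is interpreted as the second derivative of the relative entropy density, which governs volume order deviations of Gibbs fields \cite{FO}. That density vanishes on the segment from $\mu^+$ to $\mu^-$, and Theorem \ref{T1} shows how this flat direction enters.

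\subsection{Magnetization level deviations and the droplet}
In setting {\bf (B)} suppose that $m_L=m^*n-2m^*v$ is an integer of the same parity as $n$. Put
$$\Delta_L=\frac{2(m^*)^2}{\chi w}\,\frac{v^{(d+1)/d}}{n},\qquad \Phi_\Delta(\lambda)=\lambda^\kappa+\Delta(1-\lambda)^2,\qquad \Delta_c=\frac1d\Bigl(\frac{d+1}2\Bigr)^{\frac{d+1}d}.$$
For $\Delta<\Delta_c$ the only minimizer of $\Phi_\Delta$ on $[0,1]$ is $\lambda_\Delta=0$. For $\Delta>\Delta_c$ there is again a unique minimizer $\lambda_\Delta$, and it exceeds $2/(d+1)$.

\begin{theorem}\label{T2}
In setting {\bf (B)},
$$-\log\mu_\Lambda^+(M=m_L)=(1+o(1))\,w\,v^\kappa\min_{0\le\lambda\le1}\Phi_{\Delta_L}(\lambda).$$
\end{theorem}

Call a cluster \emph{microscopic} if its diameter is at most $c_0\log L$, where $c_0=c_0(d,\beta)$ is fixed in Section \ref{contours}. Let $\Drop(x,\eps)$ be the event that there are a translate $\cW$ of $W_x$ and a minus cluster $C^*$ with the following properties.
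\begin{itemize}
\item The Hausdorff distance between $C^*$ and $\cW$ is at most $\eps x^{1/d}$, and $\bigl||C^*|-m^*x\bigr|\le\eps x$.
\item Every other finite cluster is microscopic or lies within distance $\eps x^{1/d}$ of the boundary of $\cW$.
\item The infinite cluster does not enter $\cW$ deeper than $\eps x^{1/d}$.
\end{itemize}

\begin{theorem}\label{T3}
In setting {\bf (B)} let $\Delta_L\to\Delta<\infty$, and condition on $M=m_L$.

{\rm(i)} If $\Delta<\Delta_c$, then with probability tending to one all finite clusters are microscopic.

{\rm(ii)} If $\Delta>\Delta_c$, then for every $\eps>0$ the probability of $\Drop(\lambda_\Delta v,\eps)$ tends to one.
\end{theorem}

The argument for the Hausdorff estimate also applies to macroscopic droplets, for most values of the constraint.

\begin{theorem}\label{T4}
Let the spins have law $\mu^+_\Lambda$. Let $0<u_1<u_2$, where a translate of $W_{u_2}$ lies in the open unit cube. For every $\eps>0$,
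$$\int_{u_1}^{u_2}\PP\bigl(\Drop(un,\eps)^c\bigm|M\le m^*(1-2u)n\bigr)\,du\longrightarrow0.$$
\end{theorem}

The condensation scale appears in the physics literature in \cite{BK}. At very low temperatures Dobrushin and Shlosman \cite{DS} identified its exponent. In the plane, the regimes on either side of it were analyzed up to $\beta_c$ by Ioffe and Schonmann \cite{IS}, following \cite{DKS}. Biskup, Chayes and Koteck\'y derived $\Phi_\Delta$ and $\Delta_c$ heuristically in every dimension \cite{BCK1}, and proved the planar counterparts of Theorems \ref{T2} and \ref{T3} in the critical window \cite{BCK2}. The corresponding variational problem for the Cahn--Hilliard functional is solved in \cite{CC}.

To our knowledge the transition had not been established for the Ising model in any dimension $d\ge3$, at any temperature. Likewise, the theory of \cite{B1,CP} locates a droplet only in the $L^1$ sense, which allows long filaments and droplets of intermediate size. Theorems \ref{T3} and \ref{T4} exclude both, outside a thin layer at the interface. We do not describe the configuration at $\Delta=\Delta_c$, and we do not obtain Theorem \ref{T4} for each individual $u$.

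\section{Examples}

\subsection{Local observables}
Let $V(f)>0$. The infimum of $I_0$ on $\{\Theta(f)=x\}$ is $x^2/(2V(f))$. Hence $\Theta_L(f)$ has the rate function
\begin{equation}\label{scalar}
x\mapsto\inf_{s\ge0}\Bigl\{(1\vee\gamma)\frac{\bigl(x-s(\mu^-(f)-\mu^+(f))\bigr)^2}{2V(f)}+w_\gamma s^\kappa\Bigr\}.
\end{equation}
For $0<\gamma<\infty$ it is nonconvex exactly when $\mu^+(f)\ne\mu^-(f)$. In particular the deviations of the energy remain Gaussian throughout the critical window.

\subsection{The lattice gas}
Regard minus spins as particles. Conditioning on $M=m_L$ adds to the saturated vapor as many particles as would produce a liquid region of volume $v$. By Theorem \ref{T3} they remain dissolved until $\Delta$ reaches $\Delta_c$. Then a fraction $2/(d+1)$ of them condenses at once. In three dimensions this happens for $v$ of order $L^{9/4}$, at $\Delta_c=2^{4/3}/3$, and the first droplet takes half of the excess.

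\section{Proof of Theorem \ref{T1}}
Put $r=\lceil\log^2n\rceil$ and $\ell=\lceil v^{1/d}\rceil$. A cluster is \emph{large} if its diameter exceeds $r$. Let $\sigma^\pm$ be obtained from $\sigma$ by giving the sign $\pm$ to all large clusters, the infinite one included. The spin $\sigma_x^\pm$ depends only on the edges and marks within distance $r+1$ of $x$. Let $D^\pm$ be the set of sites of $\Lambda$ in large clusters of sign $\pm$. On $\Lambda$,
\begin{equation}\label{split}
\sigma=\sigma^+-2\cdot{\bf 1}_{D^-}=\sigma^-+2\cdot{\bf 1}_{D^+}.
\end{equation}
For $B\subseteq\Lambda$ define
$$S_B^\pm(f)=\sum_{x\in B}\bigl(f(\tau_x\sigma^\pm)-\mu^\pm(f)\bigr),\qquad G=S_\Lambda^+/v\in\cM.$$
For a finite set $D$ and a fixed $\lambda>0$ put
$$\xi(D)=\frac{|D|}{m^*v},\qquad \eta(D)=\min_{z\in\Z^d}\frac{|D\setminus(z+W_{\lambda v})|}{m^*v}.$$
Both are increasing in $D$. We abbreviate $\xi=\xi(D^-)$ and $\eta=\eta(D^-)$. A sequence of events is \emph{negligible} if $v^{-\kappa}$ times the logarithm of its probability tends to $-\infty$. The next two propositions are proved in Section \ref{props}.

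\begin{proposition}\label{P1}
{\rm(i)} For local $f$ and $\delta,H>0$, the event $\{|S_B^\pm(f)|>\delta v\}$ is negligible, uniformly in $B\subseteq\Lambda$ with $|B|\le Hv$.

{\rm(ii)} $\PP(\xi\ge u)\le2\exp(-c(uv)^\kappa)$ for all $u>0$.

{\rm(iii)} $\Theta_L$ and $G+\xi(\mu^--\mu^+)$ are exponentially equivalent at speed $a$.
\end{proposition}

\begin{proposition}\label{P2}
The family $G$ satisfies the LDP with speed $a$ and good rate function $J$. If $\gamma>0$, then for $u\ge0$, $\delta>0$, closed $\mathsf F\subseteq\cM$ and open $\mathsf O\subseteq\cM$,
\begin{align}
\limsup a^{-1}\log\PP(\xi\ge u,\ G\in\mathsf F)&\le-w_\gamma u^\kappa-\inf_{\mathsf F}J,\label{up}\\
\liminf a^{-1}\log\PP(\xi\ge u-\delta,\ G\in\mathsf O)&\ge-w_\gamma u^\kappa-\inf_{\mathsf O}J.\label{low}
\end{align}
Moreover, given $\lambda,\eps>0$ there is $\delta>0$ such that for all closed $\mathsf F$,
\begin{equation}\label{shape}
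\limsup a^{-1}\log\PP(\xi\ge\lambda-\delta,\ \eta\ge\eps,\ G\in\mathsf F)\le-w_\gamma\lambda^\kappa-\delta-\inf_{\mathsf F}J.
\end{equation}
\end{proposition}

We claim that $(G,\xi)$ satisfies the LDP on $\cM\times[0,\infty)$ with speed $a$ and good rate function $J(\Theta)+w_\gamma s^\kappa$. If $\gamma=0$, then $a\ll v^\kappa$, and $\xi$ is exponentially equivalent to $0$ by Proposition \ref{P1}(ii). The claim follows in this case.

Let $\gamma>0$. Both coordinates are exponentially tight, so it suffices to estimate the probabilities of small neighborhoods of a point $(\Theta,s)$. The upper estimate is \eqref{up}. For the lower one assume $J(\Theta)<\infty$, and apply \eqref{low} with $u=s$ to a ball $\mathsf O$ about $\Theta$. If the ball is small, then \eqref{up} and the lower semicontinuity of $J$ show that $\{\xi\ge s+\delta,\ G\in\mathsf O\}$ has a strictly larger exponential cost. It can therefore be subtracted, which proves the claim.

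The theorem now follows from the contraction principle and Proposition \ref{P1}(iii), by \cite[Theorems 4.2.1 and 4.2.13]{DZ}. \qed

\section{Proof of Theorem \ref{T2}}
For $m\equiv n\pmod 2$ write $\pi(m)=\PP(M=m)$ and $\psi(m)=\sqrt{\log(n/\pi(m))}$.

\begin{lemma}\label{lip}
There are $c,c'>0$ such that, for large $L$, the function $\min(\psi,c\sqrt n)$ is $c'n^{-1/2}$-Lipschitz.
\end{lemma}

\begin{proof}
Let $N_\pm$ count the isolated vertices of $\omega$ with spin $\pm$. Given $\sigma$, the interior even sites are isolated independently, each with probability at least $(1-p)^{2d}$. Thus $\PP(N_++N_-\le c_1n)\le e^{-c_1n}$ for some $c_1>0$. Given $\omega$ and the signs of the other clusters, $N_+$ is binomial with parameter $1/2$. Therefore $\PP(|N_+-N_-|\ge x)\le2e^{-x^2/(2n)}$, and the ratio of consecutive binomial weights gives
$$\pi(m\pm2)\ge\EE\Bigl[\frac{N_\mp}{N_\pm+1};\ M=m\Bigr].$$
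Suppose $\psi(m)\le c\sqrt n$ with $c$ small. Given $M=m$, with probability at least $1-3/n$ we have $N_++N_-\ge c_1n$ and $|N_+-N_-|\le\sqrt{2n}\,\psi(m)$. Hence $\pi(m\pm2)\ge\pi(m)\exp(-c'\psi(m)/\sqrt n)$, which implies $\psi(m\pm2)\le\psi(m)+c'/\sqrt n$.
\end{proof}

Passing to subsequences, we may assume that $\gamma$ exists. Let $I_*$ be the value of \eqref{scalar} for $f=\sigma_0$ and $x=-2m^*$. Then $aI_*\sim wv^\kappa\min\Phi_{\Delta_L}$, and $a\gg\log n$. Theorem \ref{T1} gives $\pi(m_L)\le e^{-a(I_*+o(1))}$.

The function \eqref{scalar} is continuous on $(-\infty,0]$. So for each $\delta>0$, Theorem \ref{T1} also provides $m'\in(m_L,m_L+\delta v)$ with $\pi(m')\ge e^{-a(I_*+o(1))}$.

If $\gamma<\infty$, then $v/\sqrt n=O(\sqrt a)$, and Lemma \ref{lip} gives $\psi(m_L)\le\psi(m')+c'\delta\sqrt a$.

If $\gamma=\infty$, partition $\Lambda\setminus\partial\Lambda$ into boxes of size $c'(\delta v)^{1/d}$, with $c'$ large. When $M=m'$, one of these boxes has average spin at least $m^*/2$, hence spin sum at least $\delta v$. Some lexicographic initial segment of this box has spin sum exactly $(m'-m_L)/2$. There are at most $n$ such segments in all, and each has $O((\delta v)^\kappa)$ boundary edges. Flipping the segment gives $\pi(m_L)\ge n^{-1}e^{-c'(\delta v)^\kappa}\pi(m')$.

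In both cases we finish by letting $\delta\to0$. \qed

\section{Proofs of Theorems \ref{T3} and \ref{T4}}
Both theorems rest on the following regularity statement, proved in Section \ref{reg}. It turns an $L^1$ description into a uniform one, provided that changing the magnetization by $k$ gains at most a factor of order $e^{Hk/\ell}$.

\begin{proposition}\label{P3}
Let the spins have law $\mu^+_\Lambda$ and let $n^{\kappa+\eps_0}\le v\le n$. Let $\mathsf I=\mathsf I_L\subseteq\R$ and $\nu=\PP(\,\cdot\mid M\in\mathsf I)$. Suppose that, for a constant $H$ and all $k\ge0$,
\begin{equation}\label{H1}
\PP(M\in\mathsf I)\ge e^{-Hv^\kappa},\qquad \PP(\dist(M,\mathsf I)\le k)\le2ne^{Hk/\ell}\,\PP(M\in\mathsf I).
\end{equation}
Suppose also that, for a fixed $u\ge0$ and a random integer translate $\cW$ of $W_{uv}$, taken empty if $u=0$,
\begin{equation}\label{H2}
|D^-\setminus\cW|+|D^+\cap\cW|+|(\cW\cap\Z^d)\setminus\Lambda|=o(v)\quad\text{in $\nu$-probability}.
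\end{equation}
If $u=0$, then with $\nu$-probability tending to one all finite clusters are microscopic. If $u>0$, then $\nu(\Drop(uv,\eps))\to1$ for every $\eps>0$.
\end{proposition}

Under the first condition in \eqref{H1}, negligible events have vanishing $\nu$-probability. Proposition \ref{P1}(i), which remains valid for $v=n$, and a union bound over translates then give
\begin{equation}\label{mass}
|D^-\cap\cW|+|D^+\cap\cW|=\frac12\sum_{x\in\cW\cap\Lambda}(\sigma_x^+-\sigma_x^-)=m^*|\cW\cap\Lambda|+o(v)
\end{equation}
in $\nu$-probability.

\begin{proof}[Proof of Theorem \ref{T3}]
Take $\mathsf I=\{m_L\}$. By Theorem \ref{T2} we have $\psi(m_L)=O(v/\sqrt n)$. Lemma \ref{lip} yields $\pi(m)\le\pi(m_L)\exp(c'|m-m_L|v/n)$ for all $m$. Since $v/n=O(1/\ell)$, this proves \eqref{H1}.

By \eqref{split}, the condition $M=m_L$ means $G(\sigma_0)=-2m^*(1-\xi)$. The LDP for $(G,\xi)$ and Theorem \ref{T2} therefore imply $\xi\to\lambda_\Delta$ in $\nu$-probability. For $\Delta<\Delta_c$ this is \eqref{H2} with $u=0$.

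For $\Delta>\Delta_c$ take $\lambda=\lambda_\Delta$ in \eqref{shape}, with
$$\mathsf F=\{\Theta:\ |\Theta(\sigma_0)+2m^*(1-\lambda)|\le\delta'\}$$
and $\delta'$ much smaller than $\delta$. Comparison with Theorem \ref{T2} shows that $\eta\to0$ in $\nu$-probability. So for some translate $\cW$ of $W_{\lambda v}$ we have $|D^-\setminus\cW|=o(v)$ and $|D^-\cap\cW|=m^*\lambda v+o(v)$. Together with \eqref{mass} this gives \eqref{H2}. Proposition \ref{P3} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Take $v=n$ and $\mathsf I=(-\infty,m^*(1-2u)n]$. Fix $u\in[u_1,u_2]$. By {\bf (W)} and the Wulff inequality, under $\nu$ the profile approaches the set of profiles of translates of $W_u$ contained in the unit cube. Thus for some translate $\cW$ of $W_{un}$ the average spin is $-m^*+o(1)$ in $\cW$ and $m^*+o(1)$ in $\Lambda\setminus\cW$. Now \eqref{split} and Proposition \ref{P1}(i) give \eqref{H2}.

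The function $g(u)=-n^{-\kappa}\log\PP(M\le m^*(1-2u)n)$ is nondecreasing and nonnegative. By {\bf (W)} it is bounded on $(-\infty,u_2]$, uniformly in large $L$. The Hardy--Littlewood maximal inequality shows that, outside a set of $u\in[u_1,u_2]$ of measure at most $c'/H$,
$$g(u)-g(u')\le m^*H(u-u')\qquad\text{for all }u'<u.$$
For such $u$ and large $H$, condition \eqref{H1} holds. Apply Proposition \ref{P3} to each fixed $u$, along those $L$ for which $u$ is not exceptional. By dominated convergence, the upper limit of the integral in the theorem is at most $c'/H$. Let $H\to\infty$.
\end{proof}

\section{Properties of the large clusters}\label{props}
Two consequences of the coupling will be used repeatedly. First, let $T\subseteq E(\cD)$ be finite. If closing the edges of $T$, with the spins unchanged, maps an event $\mathcal A$ into an event $\mathcal A'$, then
\begin{equation}\label{close}
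\PP(\mathcal A)\le(1-p)^{-|T|}\,\PP(\mathcal A').
\end{equation}
Second, let $|B|=O(n)$ and $B^r\subseteq\cD$. By {\bf (M)} and the monotone coupling of FK measures, the law of the edges in $E(B)$, given any configuration outside $E(B^r)$, is within total variation distance $n^{-10}$ of its infinite volume law. We refer to this as \emph{mixing}.

\subsection{Contours}\label{contours}
We use the coarse graining of \cite{P}. For a large integer $K$ and $z\in\Z^d$ define the \emph{tile} $t_z=Kz+\{0,\dots,K-1\}^d$. For $z$ in $\GG=\{z:Kz\in\cD\}$ define the \emph{block} $B_z=(Kz+[-2K,2K]^d)\cap\cD$, a box of size $2K$. Call $z\in\GG$ good or bad according to its block. For finite $\Gamma\subseteq\GG$ put $E_\Gamma=\bigcup_{z\in\Gamma}E(B_z)$. At least $5^{-d}|\Gamma|$ of these blocks are disjoint, so {\bf (P)} gives
\begin{equation}\label{bad}
\PP(\text{all $z\in\Gamma$ are bad}\mid\text{edges outside }E_\Gamma)\le\eps_K^{|\Gamma|},\qquad\eps_K\to0\text{ as }K\to\infty.
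\end{equation}

Let $\rho=20$. A set is $\rho$-connected if it is connected by steps of length at most $\rho$. The number of $\rho$-connected sets of $j$ points which come within distance $\rho j$ of a given point is at most $c_d^j$. Fix $K$ so large that
\begin{equation}\label{K}
\bar\eps:=2^{13^d}e\,\eps_K\le(e\,c_d)^{-1}.
\end{equation}
A \emph{contour} is a $\rho$-connected component of the set of bad sites. It is \emph{long} if its diameter exceeds $R=8\rho\log n$, in which case it has more than $8\log n$ points. Fix $c_0$ with $c_0\log L\ge K(R+2)$ for all large $L$.

Let $\cC$ be the union of the long contours whose convex hull contains some $z$ with $t_z\cap\Lambda\ne\emptyset$. When $\cD=\Lambda$, these are all the long contours. Summing \eqref{bad} over families of contours gives
\begin{equation}\label{peierls}
\EE e^{|\cC|}\le\exp\Bigl(n\sum_{j>8\log n}e^{-j}\Bigr)\le2.
\end{equation}

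Let $C$ be a cluster of diameter at least $K$, which may be infinite if $\cD=\Lambda$. Let $A(C)$ be the smallest set containing $\{z:t_z\cap C\ne\emptyset\}$ and containing the nearest neighbors of each of its good sites.

\begin{lemma}\label{geom}
The set $A(C)$ is connected, and each of its points is within distance $3$ of some $z$ with $t_z\cap C\ne\emptyset$. For every component $Z$ of its complement, the sites of $A(C)$ adjacent to $Z$ lie in a single contour.
\end{lemma}

\begin{proof}
We first show that $C$ contains the crossing cluster of $B_z$ for each good $z\in A(C)$. If $t_z$ meets $C$, there are two possibilities. Either $C$ contains a path of diameter at least $K/2$ in $B_z$, or $C$ is infinite and $B_z$ meets $\partial\cD$. In both cases the assertion holds. The crossing clusters of neighboring good blocks are joined inside the overlap of the blocks, so the assertion propagates through $A(C)$. This proves the first statement.

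When $\cD=\Lambda$, a good block belonging to a finite $C$ cannot meet $\partial\Lambda$, so $A(C)\subseteq\GG$. For infinite $C$, the set $A(C)$ contains the complement of $\GG$ and its neighbors. In all cases $\partial A(C)$ thus consists of bad sites of $\GG$. Both $Z$ and its complement are connected. Hence the sites adjacent to $Z$ form a set connected by steps of length one in the maximum norm \cite{DP,T}.
\end{proof}

For finite $C$ let $\hat A(C)$ be $A(C)$ together with the finite components of its complement. The contour containing $\partial\hat A(C)$ is the \emph{outer contour} of $C$. Its convex hull contains $A(C)$. By \eqref{bad}, in setting {\bf (A)} the cluster of a given site is therefore finite and large with probability at most $e^{-cr}$. Since $-\sigma^-$ and $\sigma^+$ have the same law, it follows that in this setting
\begin{equation}\label{approx}
\PP(\sigma_x^+\ne\sigma_x)\le e^{-cr},\qquad\EE f(\sigma^\pm)=\mu^\pm(f)+O(n^{-10}).
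\end{equation}

Let $U$ be the union of the tiles $t_z$, $z\in\hat A(C)$, over all large finite clusters $C$ meeting $\Lambda$. Their outer contours lie in $\cC$. The Loomis--Whitney inequality gives $|B|^\kappa\le|\partial B|$ for every finite $B\subseteq\Z^d$. Hence
\begin{equation}\label{U}
D^-\subseteq U,\qquad|U|^\kappa\le|\partial U|\le K^d|\cC|.
\end{equation}

\subsection{Bulk estimates}
Let $f$ be local and let $B\subseteq\Lambda$ satisfy $B^{4r}\subseteq\cD$. Split $B$ into residue classes modulo $9r$. Within one class, by mixing and \eqref{approx}, each summand of $S_B^\pm(f)$ has conditional mean $O(n^{-10})$ given the others. Hoeffding's lemma within the classes and H\"older's inequality across them give
$$\log\EE e^{tS_B^\pm(f)}\le|t|n^{-8}+c'r^dt^2|B|.$$
Therefore
\begin{equation}\label{conc}
\PP(|S_B^\pm(f)|>x)\le2\exp\bigl(-cx^2/(r^d|B|)\bigr),\qquad x\ge1.
\end{equation}
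The same bound holds conditionally on the edges and marks outside $B^{4r}$. When $\cD=\Lambda$, the sites within distance $4r$ of $\partial\Lambda$ number $O(rn^\kappa)=o(v)$. They can be discarded in estimates of precision $\delta v$.

Put $b=r^{d+3}$. Partition $\Lambda$ into a grid of boxes, called \emph{cells}, with sides between $b$ and $3b/2$. The \emph{core} $Y^\circ$ of a cell $Y$ consists of its sites at distance more than $4r$ from its complement. Given $f$ and $\delta>0$, call $Y$ \emph{regular} if $Y^{2r}\cap\cD$ is a good box of size $b$ and $|S_Y^\pm(g)|\le\delta|Y|$ for $g=f$ and $g=\sigma_0$.

\begin{lemma}\label{cells}
Let $\delta<m^*$. Exactly one large cluster comes within distance $r/2$ of a regular cell $Y$, and it occupies between $(m^*-\delta)|Y|$ and $(m^*+\delta)|Y|$ of its sites. For each $\delta'>0$, the event that the irregular cells have total volume more than $\delta'v$ is negligible.
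\end{lemma}

\begin{proof}
As in Lemma \ref{geom}, such a cluster must contain the crossing cluster of $Y^{2r}\cap\cD$. It occupies $\frac12\sum_Y(\sigma^+-\sigma^-)$ sites of $Y$.

By {\bf (P)} and \eqref{conc} applied to the core, $Y$ is irregular with probability at most $n^{-2}$, conditionally on everything outside $Y^{2r}$. Among any $j$ cells, at least $2^{-d}j$ have disjoint $2r$-neighborhoods. So there are $j$ or more irregular cells with probability at most $n^{-2^{-d}j}$. Finally, $v/b^d\gg v^\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Part (i) follows from \eqref{conc}, and part (ii) from \eqref{peierls} and \eqref{U}.

For (iii), let $y$ be the total volume of the regular cells whose large cluster has sign $-$, and let $y'$ be the total volume of the irregular cells. Near a regular cell, $\sigma$ coincides with $\sigma^+$ or $\sigma^-$, according to the sign of its large cluster. Hence
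\begin{align*}
v\,(\Theta_L(f)-G(f))&=y\,(\mu^-(f)-\mu^+(f))+O(\delta y+y'),\\
m^*v\,\xi&=m^*y+O(\delta y+y').
\end{align*}
By (ii), $\xi\le H$ outside an event of probability $2e^{-c(Hv)^\kappa}$. Apply Lemma \ref{cells}, and let $\delta,\delta'\to0$ and then $H\to\infty$.
\end{proof}

\begin{lemma}\label{gauss}
Let $B=B_L$ be a union of a bounded number of cubes of side $O(\ell)$. There is $G'$, exponentially equivalent to $G$ at speed $a$, with the following property. For any events $\mathcal A_L\in\cF_B$ of positive probability, the conditional laws of $G'$ given $\mathcal A_L$ satisfy the LDP with speed $a$ and good rate function $J$.
\end{lemma}

\begin{proof}
We use Bernstein's blocking. Let $\Lambda'$ be the union of the cores of the cells not meeting $B$, and put $G'=S^+_{\Lambda'}/v$. The set $\Lambda\setminus\Lambda'$ consists of $O(nr^{-d-2})$ sites outside the cores and $O(v)$ further sites. Applying \eqref{conc} to these two parts proves the exponential equivalence.

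Put $t=a/v\le n^{-1/(d+1)}$. By mixing and \eqref{approx}, conditionally on everything outside a cell $Y$, the expectation of $\exp(tS^+_{Y^\circ}(f))$ is
$$1+\tfrac12t^2|Y^\circ|\,(V(f)+o(1))+O(t^3b^{3d}+n^{-9}),$$
uniformly in the conditioning. Since $tb^{2d}\to0$ and $|\Lambda'|\sim n$, successive conditioning gives
$$a^{-1}\log\EE\bigl[e^{aG'(f)}\bigm|\mathcal A_L\bigr]\to\frac{V(f)}{2(1\vee\gamma)}.$$
The G\"artner--Ellis theorem in its projective form \cite[Corollary 4.6.11]{DZ} completes the proof.
\end{proof}

\subsection{Localization}
Let $D_B$ be the set of sites of $\Lambda$ lying in large minus clusters which are contained in $B\setminus\partial B$. It is $\cF_B$-measurable, and $D_B\subseteq D^-$. Write $\mathsf F^\delta$ for the closed $\delta$-neighborhood of $\mathsf F\subseteq\cM$. The next lemma cuts the large clusters along a surface of small cross-section, in the spirit of the minimal section arguments of \cite{B1,CP}.

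\begin{lemma}\label{loc}
Given $H,\delta>0$ there are integers $N,\alpha$ such that, for large $L$ and all $u,\eps\ge0$ and closed $\mathsf F$,
\begin{multline*}
\PP(\xi\ge u,\ \eta\ge\eps,\ G\in\mathsf F)\le2e^{-Hv^\kappa}\\
+e^{\delta v^\kappa}\max_B\PP\bigl(\xi(D_B)\ge u-\delta,\ \eta(D_B)\ge\eps-\delta,\ G\in\mathsf F^\delta\bigr).
\end{multline*}
Here $B$ runs over the unions of at most $N$ cubes of side $\alpha\ell$ which meet $\Lambda$ and are at mutual distance at least $\ell$.
\end{lemma}

\begin{proof}
By \eqref{peierls} and \eqref{U} we may assume $|U|\le H_1v$ and $|\partial U|\le H_1v^\kappa$, where $H_1$ depends only on $H$, $K$ and $d$. Consider a periodic array of cubes $Q$ of side $\alpha\ell$ and period $(\alpha+1)\ell$. Averaging over its translates, we find one for which
$$\Bigl|U\setminus\bigcup Q\Bigr|\le\frac{6dH_1v}\alpha,\qquad\Bigl|U\cap\bigcup\partial Q\Bigr|\le\frac{6dH_1v^\kappa}\alpha.$$
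For $\alpha\ge6d$ it follows that
$$\sum_Q|U\cap Q|^\kappa\le\sum_Q|\partial(U\cap Q)|\le2H_1v^\kappa.$$
Keep the $N$ cubes with the largest $|U\cap Q|$. Each of the others has $|U\cap Q|\le H_1v/N$, so together they contain at most $2H_1^{1+1/d}N^{-1/d}v$ sites of $U$. Fix $N$, independently of $\alpha$, to make this at most $m^*\delta v/3$. Let $B$ be the union of the kept cubes which meet $\Lambda$.

Let $\Sigma\subseteq U$ be the set of sites of $\partial B$ lying in large minus clusters that meet $\Lambda$. Close all edges touching $\Sigma$. Every site of the old $D^-\cap B$ at distance more than $r+1$ from $\Sigma$ belongs to the new $D_B$. Also, $\sigma^+$ changes only within distance $r+1$ of $\Sigma$. These exceptional sites number $O(r^dv^\kappa)=o(v)$. For large $\alpha$ and $L$, the new configuration thus lies in the event on the right of the asserted inequality.

There are polynomially many choices of $B$. Given $B$, the set $\Sigma$ has at most $6dH_1v^\kappa/\alpha$ points, chosen among $O(N\alpha^{d-1}v^\kappa)$. The number of choices of $\Sigma$, multiplied by the factor in \eqref{close}, is therefore at most $\exp(c'\alpha^{-1}v^\kappa\log\alpha)$, with $c'$ independent of $\alpha$. Take $\alpha$ large.
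\end{proof}

\subsection{The surface cost}
For a cube $Q$ of side $\alpha\ell$ let $Q'=Q^{\lfloor\ell/3\rfloor}$. Let $\phi^\zeta$ be the FK measure on $Q'$ with boundary condition $\zeta$, together with the marks, and let $\phi^1$ be the wired one. The next lemma follows the idea of Alexander \cite{A}.

\begin{lemma}\label{ratio}
For large $L$, all $\zeta$ and all $\mathcal A\in\cF_Q$, we have $\phi^\zeta(\mathcal A)\le2\phi^1(\mathcal A)$.
\end{lemma}

\begin{proof}
We may assume that $\mathcal A$ has positive probability. Let $Q_i=Q^{\lfloor i\ell/9\rfloor}$, and let $\varsigma$ be the configuration on $E(Q_2)\setminus E(Q_1)$. Call $\varsigma$ \emph{screening} if at most one of its clusters joins $\partial Q_1$ to $\partial Q_2$. This holds if all cubes of side $\lfloor\ell/100\rfloor$ inside the shell are good. By {\bf (P)}, it has infinite volume probability tending to one.

For screening $\varsigma$, the boundary condition induced on $Q_1$ depends on $\varsigma$ alone. So $\phi^\zeta(\mathcal A\mid\varsigma)=\phi^1(\mathcal A\mid\varsigma)$, that is,
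$$\phi^\zeta(\mathcal A)\,\frac{\phi^\zeta(\varsigma\mid\mathcal A)}{\phi^\zeta(\varsigma)}=\phi^1(\mathcal A)\,\frac{\phi^1(\varsigma\mid\mathcal A)}{\phi^1(\varsigma)}.$$
By mixing, the four laws of $\varsigma$ in this identity are within $n^{-10}$ of its infinite volume law. Hence there is a screening $\varsigma$ at which both fractions are $1+o(1)$.
\end{proof}

\begin{lemma}\label{cost}
For $u>0$ we have $v^{-\kappa}\log\PP(\xi\ge u)\to-wu^\kappa$. Given $\lambda,\eps>0$ there is $\delta>0$ such that
$$\limsup v^{-\kappa}\log\PP(\xi\ge\lambda-\delta,\ \eta\ge\eps)\le-w\lambda^\kappa-\delta.$$
\end{lemma}

\begin{proof}
\emph{The lower bound.} Let $u'>u$, and choose a cube $Q\subseteq\Lambda$ of side $\alpha\ell$ into which $W_{2u'v}$ fits. The event $\sum_Q\sigma_x\le m^*|Q|-2m^*u'v$ is decreasing. By the FKG inequality its probability is at least its $\mu_Q^+$-probability, which is $\exp(-(w+o(1))(u'v)^\kappa)$ by {\bf (W)}. Outside a negligible event it implies $\xi\ge u$, by \eqref{split} and Proposition \ref{P1}(i). Let $u'\downarrow u$.

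\emph{The upper bounds in setting {\bf (A)}.} Consider first one cube $Q$ under $\phi^1$, whose spins have law $\mu^+_{Q'}$. Apply \eqref{split} and \eqref{conc} in this domain. Outside a negligible event,
$$\sum_{x\in B'}(m^*-\sigma_x)\ge2|D_Q\cap B'|-o(v)$$
for $B'=Q'$ and for all sets $B'=Q'\setminus(z+W_{\lambda v})$. Thus {\bf (W)} gives
\begin{equation}\label{onecube}
\limsup v^{-\kappa}\log\phi^1\bigl(\xi(D_Q)\ge u,\ \eta(D_Q)\ge\eps\bigr)\le-\mathcal P_*(u,\eps),
\end{equation}
where
$$\mathcal P_*(u,\eps)=\inf\Bigl\{\mathcal P(S):\ |S|\ge u,\ \inf_{z\in\R^d}|S\setminus(z+W_\lambda)|\ge\eps\Bigr\}.$$
This quantity does not depend on $\alpha$. We have $\mathcal P_*(u,0)=wu^\kappa$, and for $\eps=0$ the bound is uniform on bounded ranges of $u$, by monotonicity.

Now let $B$ be as in Lemma \ref{loc}, with cubes $Q_i$. The cubes $Q_i'$ are disjoint. By Lemma \ref{ratio}, the probability that $\xi(D_{Q_i})=u_i$ for all $i$ is at most $\exp(-v^\kappa(w\sum u_i^\kappa-o(1)))$, for bounded $u_i$. Very large values are excluded by Proposition \ref{P1}(ii), and only polynomially many values remain. Since $\sum u_i^\kappa\ge(\sum u_i)^\kappa$, Lemma \ref{loc} yields the first upper bound.

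For the second, use the stability of the Wulff inequality to choose $\theta<\min(\lambda,\eps/4)$ with $\mathcal P_*(\lambda-\theta,\eps/2)>w\lambda^\kappa$. Order the cubes so that $u_1$ is largest. Suppose that $\sum u_i\ge\lambda-2\delta$ and $\eta(D_B)\ge\eps-\delta$, with $\delta$ small. There are three cases.
\begin{itemize}
\item If $u_1\le\lambda-\theta$, then $\sum u_i^\kappa\ge(\lambda-2\delta)(\lambda-\theta)^{-1/d}$.
\item If $u_1>\lambda-\theta$ and $\sum_{i\ge2}u_i\ge\theta$, then $\sum u_i^\kappa\ge(\lambda-\theta)^\kappa+\theta^\kappa$.
\item Otherwise $u_1>\lambda-\theta$ and $\eta(D_{Q_1})\ge\eps/2$, and we apply Lemma \ref{ratio} and \eqref{onecube} to $Q_1$.
\end{itemize}
In each case the cost exceeds $w\lambda^\kappa$ by an amount that stays positive as $\delta\to0$. Lemma \ref{loc} now gives the second bound.

\emph{The upper bounds in setting {\bf (B)}.} Couple the two settings so that the spins in {\bf (B)} dominate those in {\bf (A)}. Fix $B$ as in Lemma \ref{loc}. Let $B'$ be $B\cap\Lambda$, or one of the sets $(B\cap\Lambda)\setminus(z+W_{\lambda v})$. By \eqref{split} and Proposition \ref{P1}(i), outside a negligible event, $|D^-\cap B'|$ in {\bf (B)} exceeds its counterpart in {\bf (A)} by at most $m^*\delta v$, for all these $B'$. Thus $\xi(D_B)$ and $\eta(D_B)$ in {\bf (B)} are at most $\xi+\delta$ and $\eta+\delta$ in {\bf (A)}. Lemma \ref{loc} transfers both upper bounds.
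\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
The LDP for $G$ is Lemma \ref{gauss} with $B=\emptyset$. It also gives \eqref{up} and \eqref{low} for $u=0$.

Let $\gamma>0$, so that $wv^\kappa\sim w_\gamma a$. Choose the maximizing $B$ in Lemma \ref{loc} and put
$$\mathcal A=\{\xi(D_B)\ge u-\delta,\ \eta(D_B)\ge\eps-\delta\}\in\cF_B.$$
Up to an error which is superexponentially small at speed $a$,
$$\PP(\mathcal A,\ G\in\mathsf F^\delta)\le\PP(\xi\ge u-\delta,\ \eta\ge\eps-\delta)\,\PP(G'\in\mathsf F^{2\delta}\mid\mathcal A).$$
Lemmas \ref{cost} and \ref{gauss} bound the two factors. Since $J$ is a good rate function, $\inf_{\mathsf F^{2\delta}}J\to\inf_{\mathsf F}J$. Letting $\delta\to0$ and $H\to\infty$ proves \eqref{up} and \eqref{shape}.

For \eqref{low} use Lemma \ref{loc} with $\eps=0$, $\mathsf F=\cM$ and $H>wu^\kappa$. By Lemma \ref{cost}, for some $B$ the event $\mathcal A$ has probability at least $\exp(-(wu^\kappa+2\delta)v^\kappa)$. It implies $\xi\ge u-\delta$. Condition on it, apply the lower bound of Lemma \ref{gauss}, and let $\delta$ decrease to $0$.
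\end{proof}

\subsection{Absence of filaments: proof of Proposition \ref{P3}}\label{reg}
We prove a probabilistic analogue of De Giorgi's density estimate for almost minimal sets, see \cite{Ma}. In it, resampling replaces the comparison with a competitor. Throughout, $\cD=\Lambda$.

\medskip
\emph{Step 1: the two phases.}
Call a cluster \emph{dominant} if it is infinite, or if it has diameter at least $K$ and its outer contour is long. Every cluster which is not microscopic is dominant. For dominant $C$, let $\bar A(C)$ be $A(C)$ together with those finite components of its complement whose contour, in the sense of Lemma \ref{geom}, is not long. Then
\begin{equation}\label{Abar}
\partial\bar A(C)\subseteq\cC,\qquad\dist(Kz,C)\le K(R+4)\quad\text{for }z\in\bar A(C).
\end{equation}
For $s=\pm$ let $U^s$ be the union of $\cC$ and of the sets $\bar A(C)$ over dominant clusters of sign $s$. Then $\partial U^s\subseteq\cC$.

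We also need the following fact: \emph{a cluster $C$ of diameter at least $K$ which meets a block $B_z$ with $z\in\cC$ is dominant.} Otherwise the long contour through $z$ is at distance more than $\rho$ from $\partial\hat A(C)$. As $z$ is within distance $2$ of $A(C)$, this whole contour lies inside $\hat A(C)$. That is impossible, because $\hat A(C)$ has diameter at most $R$.

\medskip
\emph{Step 2: cutting and resampling.}
For $z_0\in\GG$ and $0\le i\le\ell$ let $\mathsf Q_i=z_0+[-\rho i,\rho i]^d$. Call $(z_0,i,s)$ \emph{admissible} if $s=-$, or if all tiles of $\mathsf Q_{i+1}$ lie in $\Lambda\setminus\partial\Lambda$. Put
$$\Gamma=\cC\cap\mathsf Q_i,\qquad\Sigma=U^s\cap(\mathsf Q_{i+1}\setminus\mathsf Q_i),\qquad y=|U^s\cap\mathsf Q_{i+1}|.$$
Fix an admissible triple and values of $\Gamma,\Sigma,y$. Let $\mathcal A$ be the event that these values occur and that $M\in\mathsf I$. We claim that
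\begin{equation}\label{surgery}
\nu(\mathcal A)\le4n\,(\bar\eps/e)^{|\Gamma|}\exp\bigl(c'|\Sigma|+c'y/\ell\bigr).
\end{equation}

Let $T$ be the set of edges of $E(\Lambda)\setminus E_\Gamma$ with an end in a tile of $\Sigma$. Starting from a configuration in $\mathcal A$, close the edges of $T$. The sites of $\Gamma$ remain bad.

Call the clusters formed by the open edges outside $E_\Gamma$ \emph{pieces}. A piece is \emph{attached} if it meets a block of $\Gamma$. An attached piece is \emph{big} if it also meets a tile $t_z$ with $\dist(z,\Gamma)\ge10$. The attached pieces that are not big have total size at most $(19K)^d|\Gamma|$. After $T$ has been closed, two further statements hold.

(a) \emph{There are at most $j=1+13^d|\Gamma|+(7K)^d|\Sigma|$ big pieces.} A finite big piece meets a tile $t_z$ with $z\in\GG$ and $\dist(z,\Gamma)=6$. At most $(7K)^d|\Sigma|$ pieces do so with $\dist(z,\Sigma)\le3$. Any other such $z$ was good, since otherwise it would lie in $(\cC\cap\mathsf Q_{i+1})\setminus\Gamma\subseteq\Sigma$. Its block has no edge in $T\cup E_\Gamma$, so the piece contains the crossing cluster of $B_z$. Each of these at most $13^d|\Gamma|$ sites $z$ thus accounts for at most one piece.

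(b) \emph{The big pieces of sign $s$ have total size at most $K^dy$.} By Step 1, such a piece came from a dominant cluster of sign $s$, so all tiles it meets are indexed by $U^s$. To leave the tiles of $\mathsf Q_{i+1}$ it would have to enter a tile of $\Sigma$ at distance $\rho$ from $\mathsf Q_i$. By admissibility it would do so through an edge of $E(\Lambda)$. That edge lies in $T$ and is closed.

Let $\mathcal G$ be the $\sigma$-field generated by the edges outside $E_\Gamma$ and the signs of the unattached pieces. Let $M^*$ be the magnetization obtained by giving the sign $-s$ to all attached pieces, and put $k=((19K)^d+K^d)y$. By (a) and (b), the modified configuration lies in the $\mathcal G$-measurable event $\mathcal A^*$ defined by three conditions:
\begin{itemize}
\item $\dist(M^*,\mathsf I)\le2k$;
\item there are at most $j$ big pieces;
\item if $s=+$, the infinite piece is not attached.
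\end{itemize}
Given the edges outside $E_\Gamma$, the signs of the unattached pieces are independent of the edges in $E_\Gamma$. Hence \eqref{close} and \eqref{bad} give
$$\PP(\mathcal A)\le(1-p)^{-|T|}\,\eps_K^{|\Gamma|}\,\PP(\mathcal A^*).$$
On $\mathcal A^*$, given $\mathcal G$ and $\omega$, all big pieces receive the sign $-s$ with probability at least $2^{-j}$. When they do, $|M-M^*|\le2k$. Therefore
$$\PP(\mathcal A^*)\le2^j\,\PP(\dist(M,\mathsf I)\le4k).$$
Since $|T|\le2dK^d|\Sigma|$, the claim \eqref{surgery} follows from \eqref{H1} and \eqref{K}.

\medskip
\emph{Step 3: a union bound.}
Each $\rho$-connected component of $\Gamma$ either comes within distance $\rho$ of $\Sigma$ or is a whole long contour. By \eqref{K}, for fixed $\Sigma$ the sum of $\bar\eps^{|\Gamma|}$ over all possible $\Gamma$ is at most $e^{|\Sigma|+1}$.

The number of sets $\Sigma$ of size $x$ is at most $e^{\Psi(x)}$, where $\Psi(x)=x\log(c'\ell^{d-1}/x)$ and $\Psi(0)=0$. We take $c'$ so large that $\Psi(x)\ge x$ for all possible $x$. There are $O(n^3)$ choices of $(z_0,i,s,|\Sigma|,y)$.

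Multiply \eqref{surgery} by $e^{|\Gamma|}$, sum, and use Markov's inequality. We obtain a constant $c_2$ such that, with $\nu$-probability tending to one, every admissible triple satisfies
\begin{equation}\label{dg}
|\Gamma|\le c_2\Psi(|\Sigma|)+c_2y/\ell+6\log n.
\end{equation}

\medskip
\emph{Step 4: the iteration.}
Use regular cells with $f=\sigma_0$ and $\delta=m^*/2$. By \eqref{H1}, \eqref{peierls} and Lemma \ref{cells}, we may assume that $|\cC|=O(v^\kappa)$ and that the irregular cells have total volume $o(v)$. We also assume \eqref{H2} and \eqref{dg}. Fix a small $\eps>0$. We show that
\begin{equation}\label{near}
\text{every $z_0\in\cC$ has $Kz_0$ within distance $\eps\ell$ of the boundary of $\cW$.}
\end{equation}
For $u=0$ this means $\cC=\emptyset$.

Take $z_0\in\GG$ with $Kz_0$ farther away. Let $s=+$ if $Kz_0\in\cW$, and $s=-$ otherwise. Put $i_0=\lfloor\eps\ell/(4K\rho)\rfloor$ and $y_i=|U^s\cap\mathsf Q_i|$. By the last term of \eqref{H2}, the triples $(z_0,i,s)$ with $i<i_0$ are admissible.

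First, $y_{i_0}=o(v)$. Indeed, only $o(v)$ sites $z$ lie within distance $2b$ of $\cC$ or have $Kz$ in an irregular cell. Let $z\in\bar A(C)\cap\mathsf Q_{i_0}$ be any other site, with $C$ dominant of sign $s$. By \eqref{Abar}, $C$ comes within distance $K(R+5)$ of every point of the cell containing $Kz$. So $C$ is the large cluster of this cell and occupies at least a fraction $m^*/2$ of it. The cell lies on the same side of the boundary of $\cW$ as $Kz_0$. By \eqref{H2}, such cells have total volume $o(v)$.

Let $x_i=y_{i+1}-y_i=|\Sigma|$. Since $\partial(U^s\cap\mathsf Q_{i+1})\subseteq\Gamma\cup\Sigma$, the isoperimetric inequality and \eqref{dg} give
$$y_{i+1}^\kappa\le(c_2+1)\Psi(x_i)+c_2y_{i+1}/\ell+6\log n,\qquad i<i_0.$$
If $y_{i+1}\ge r$, the last two terms are $o(y_{i+1}^\kappa)$. Put $\kappa'=1-1/(2d)$, so that $\Psi(x)\le c'\ell^{d-1}(x/\ell^{d-1})^{\kappa/\kappa'}$. We obtain $x_i/\ell^{d-1}\ge c\,(y_{i+1}/\ell^d)^{\kappa'}$. By concavity,
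$$(y_{i+1}/\ell^d)^{1/(2d)}-(y_i/\ell^d)^{1/(2d)}\ge c/\ell.$$
As $y_{i_0}=o(\ell^d)$, this cannot hold for all $i\in[i_0/2,i_0)$. Hence $y_{i_1}<r$ for some $i_1$ with $i_0/2\le i_1\le i_0$.

Since $i_1>r$, there is $i<i_1$ with $x_i=0$. For this $i$ the set $\Gamma$ is a union of whole long contours, while \eqref{dg} gives $|\Gamma|\le6\log n+o(1)$. A long contour has more than $8\log n$ points, so $\Gamma=\emptyset$. Thus $z_0\notin\cC$, which proves \eqref{near}.

\medskip
\emph{Step 5: conclusion.}
If $u=0$, there is no long contour, so all finite clusters are microscopic.

Let $u>0$. For a finite dominant cluster $C$, the set $A(C)$ lies in the convex hull of its outer contour. By \eqref{near} and the convexity of $\cW$, the cluster lies within distance $2\eps\ell$ of $\cW$.

Let $\cW_-$ be the convex set of points of $\cW$ at depth at least $2\eps\ell$. If a dominant cluster meets $\cW_-$, then by \eqref{Abar} and \eqref{near} it comes within distance $K(R+5)$ of every point of $\cW_-$. It is therefore the large cluster of every regular cell in $\cW_-$. Such cells exist, and by \eqref{H2} most of them have a large cluster of sign $-$. Hence exactly one dominant cluster $C^*$ meets $\cW_-$, and its sign is $-$.

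It follows that $C^*$ is within Hausdorff distance $O(\eps\ell)$ of $\cW$, and that the infinite cluster avoids $\cW_-$. All other finite dominant clusters lie within distance $2\eps\ell$ of the boundary of $\cW$. Finally, $D^-\cap\cW_-\subseteq C^*\subseteq D^-$. So \eqref{H2} and \eqref{mass} give $|C^*|=m^*uv+O(\eps v)$. Since $\eps$ is arbitrary, Proposition \ref{P3} is proved. \qed

\end{document}
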